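\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{step}{Step}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}

\title{Convergence and Convergence Rate of Blow-Up Profiles
for the Cubic Wave Equation in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\small {\bfseries Abstract.}
We study the singularities of the focusing cubic wave equation in three space dimensions,
with no symmetry, sign or smallness condition on the data.
At every non-characteristic blow-up point, the rescaled solution is shown to converge to a
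single self-similar profile, and the rate of convergence is estimated.
The possible profiles are not isolated and have not been classified.
The proof avoids their classification by applying a {\L}ojasiewicz inequality on time windows.
We also show that, up to sign, the profile at the first blow-up time is always that of the
ordinary differential equation $u''=u^3$.
Up to a Lorentz transformation, the same is true at almost every non-characteristic point.
The results cover the Klein--Gordon equation and perturbations which are only
logarithmically weaker than the cubic term.
\end{quote}

\begin{quote}\small {\bfseries Keywords.}
Semilinear wave equation, blow-up profile, convergence rate, {\L}ojasiewicz--Simon inequality,
unique continuation, Liouville theorem.
\end{quote}

\begin{quote}\small {\bfseries AMS Subject Classification.}
Primary 35B44; Secondary 35L71, 35B40, 35B53.
\end{quote}

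\section{Introduction}

The equation $u_{tt}-\Delta u=u^3$ on $\R^3$ is a basic model of singularity formation in
nonlinear waves. Its simplest singular solution is $\sqrt2/(T-t)$.
Merle and Zaag \cite{mz05a}, \cite{mz05b} proved that every solution grows at this same rate
near a non-characteristic blow-up point.
It is then natural to ask whether the rescaled solution converges, and to what.
Numerical work led to the conjecture that $\sqrt2/(T-t)$ describes generic blow-up
\cite{bct}, \cite{bz}.
In one space dimension, both questions were answered in \cite{mz07} by means of a complete
list of the self-similar solutions. In higher dimensions there is no such list.
As far as we know, convergence has been proved there only under symmetry or monotonicity
conditions, or for solutions which start close to an explicit one.

Here we prove convergence at every non-characteristic point for arbitrary data of locally
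finite energy. We also identify the limit wherever the blow-up surface has a spacelike
supporting plane, and in particular at the first blow-up time.
The strategy for convergence comes from Tadi\'c's analysis of stochastic gradient search with
non-isolated extrema \cite{tadic}.
There, descent is measured over windows of time, and the {\L}ojasiewicz inequality is
used through a singular Lyapunov function which increases whenever the energy is above the
noise level.
Windows are needed in our problem too, because the rescaled equation loses energy only through
the boundary of the light cone. The loss at one instant does not control the motion inside
the cone. We show that the loss averaged over neighboring windows does.

Section \ref{s:main} states the convergence theorems, and Section \ref{s:plane} identifies the
limit. Sections \ref{s:ex1} -- \ref{s:ex3} give examples.
The proof of the convergence theorems is sketched in Section \ref{s:outline} and carried out in
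Section \ref{s:proof}. The results of Section \ref{s:plane} are proved in
Section \ref{s:proof2}.

\section{Main Results}\label{s:main}

We consider real-valued solutions of
\begin{align}\label{nlw}
 u_{tt}-\Delta u=u^3+g(u),\qquad x\in\R^3,\ t\ge0,
\end{align}
with $(u,u_t)|_{t=0}\in H^1_{loc}\times L^2_{loc}$.

\begin{assumption}\label{a1}
$g\in C^1(\R)$, and there are constants $r\in(1,\infty)$ and $C<\infty$ such that
\begin{align*}
 |g(u)|\le \frac{C(1+|u|^3)}{\log^r(2+|u|)},\qquad |g'(u)|\le C(1+u^2)
 \qquad\text{for all }u\in\R.
\end{align*}
\end{assumption}

We recall the standard Cauchy theory (see \cite{alinhac}, \cite{mz05b}).
Since $H^1\subset L^6$, a contraction argument and finite speed of propagation give a unique
maximal solution for which $(u,u_t)$ is, locally, continuous in $t$ with values in
$H^1\times L^2$.
Its domain $\Omega$ is the union of all open backward light cones, cut at $t=0$, in which the
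Cauchy problem can be solved. Unless the solution is global,
\begin{align*}
 \Omega=\{(x,t):0\le t<T(x)\}
\end{align*}
for a $1$-Lipschitz function $T:\R^3\to(0,\infty)$.
We fix a point $x_0$ and write $T_0=T(x_0)$.

\begin{assumption}\label{a2}
The solution is not global, and $x_0$ is non-characteristic, that is,
\begin{align*}
 \liminf_{x\to x_0}\frac{T(x)-T_0}{|x-x_0|}>-1.
\end{align*}
\end{assumption}

Assumption \ref{a1} plays the role of the noise condition in \cite{tadic}.
It holds for every $r$ when $g=0$ or $g(u)=-m^2u$.
Assumption \ref{a2} holds at every local minimum of $T$.
Together with the Lipschitz bound, it implies that the closed backward light cone of
$(x_0,T_0)$, without its vertex, lies in $\Omega$.

Let $B$ be the open unit ball of $\R^3$. The similarity variables at $(x_0,T_0)$ are
\begin{align}\label{sim}
 y=\frac{x-x_0}{T_0-t},\qquad s=-\log(T_0-t),\qquad w(y,s)=(T_0-t)\,u(x,t).
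\end{align}
They turn (\ref{nlw}) into
\begin{align}\label{weq}
 w_{ss}+2y\cdot\nabla w_s+3w_s
 =\operatorname{div}\big(\nabla w-(y\cdot\nabla w)y\big)-2w+w^3+\xi,
 \qquad \xi=e^{-3s}g(e^sw).
\end{align}
The set of profiles $\mathcal S$ consists of all $W\in C^\infty(\overline B)$ which solve
\begin{align}\label{stat}
 \operatorname{div}\big(\nabla W-(y\cdot\nabla W)y\big)-2W+W^3=0.
\end{align}
It contains $0$, the constants $\pm\sqrt2$, and their Lorentz transforms $\pm\kappa_d$, where
\begin{align*}
 \kappa_d(y)=\frac{\sqrt{2(1-|d|^2)}}{1+d\cdot y},\qquad d\in B.
\end{align*}
Profiles are critical points of the functional
\begin{align*}
 I(\phi)=\frac12\|\phi\|_X^2-\frac14\int_B\phi^4\,dy,\qquad
 \|\phi\|_X^2=\int_B\big(|\nabla\phi|^2-(y\cdot\nabla\phi)^2+2\phi^2\big)\,dy.
\end{align*}
Here $X$ is the completion of $H^1(B)$ in the norm $\|\cdot\|_X$, and $X'$ denotes its dual.

\begin{remark}\label{r:loj}
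$I$ is a continuous polynomial on $X$. For every $W\in\mathcal S$, there are
$\mu_W\in(1,2]$ and $M_W<\infty$ such that
\begin{align}\label{loj}
 |I(\phi)-I(W)|\le M_W\|I'(\phi)\|_{X'}^{\mu_W}
\end{align}
for all $\phi$ in a neighborhood of $W$ in $X$. If $W=\pm\kappa_d$, one can take $\mu_W=2$.
This is an instance of the {\L}ojasiewicz--Simon inequality \cite{loj}, \cite{simon}.
It is verified in the Appendix.
\end{remark}

As in \cite{tadic}, we set $r_W=1/(2-\mu_W)$, with $r_W=\infty$ when $\mu_W=2$, and
\begin{align*}
 q_W=\min\{r,r_W\}-1>0.
\end{align*}

\begin{theorem}[Convergence]\label{t1}
Under Assumptions \ref{a1} and \ref{a2}, there is $W\in\mathcal S\setminus\{0\}$ such that
\begin{align*}
 e(s):=\|w(s)-W\|_{H^1(B)}+\|w_s(s)\|_{L^2(B)}\longrightarrow0
 \qquad\text{as }s\to\infty.
\end{align*}
\end{theorem}

\begin{theorem}[Convergence Rate]\label{t2}
Under the same assumptions:
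\begin{itemize}
\item[(i)] $e(s)=O(s^{-q_W})$.
\item[(ii)] If $\mu_W=2$ and $|g(u)|\le C(1+|u|^{3-\nu})$ for some $\nu\in(0,3]$, then
$e(s)=O(e^{-cs})$ for some $c>0$.
\end{itemize}
\end{theorem}

The closest earlier results are of three kinds.
First, boundedness of $(w,w_s)$ in $H^1(B)\times L^2(B)$ is due to Merle and Zaag
\cite{mz05a}, \cite{mz05b} when $g=0$. It was extended to various perturbations in
\cite{hz}, \cite{hs}, \cite{ksv}.
Second, convergence is known in one dimension \cite{mz07} and for radial solutions away from
the origin \cite{mz11}. Caffarelli and Friedman \cite{cf} described blow-up in dimensions up to
three under positivity and monotonicity conditions on the data.
Third, solutions which start close to the explicit family are treated in
\cite{ds}, \cite{mz16}, \cite{ostermann}.
In the results of the last two kinds, the limit belongs to the explicit family.
Theorem \ref{t1} has no such restriction, and other limits do occur (Section \ref{s:ex2}).

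The cubic power is conformal in dimension three, which is why the dissipation in (\ref{weq})
is confined to $\partial B$. It is therefore not evident even that the limit points of $w$ are
stationary, and this is part of what we prove.
We do not treat other powers, or characteristic points, where multi-soliton behavior occurs
already in one dimension \cite{mz12}.

\section{Points with a Spacelike Supporting Plane}\label{s:plane}

More can be said when the solution exists, asymptotically, in a whole half-space.

\begin{assumption}\label{a3}
The solution is not global, and there is $d\in B$ such that
\begin{align*}
 T(x)\ge T_0+d\cdot(x-x_0)-o(|x-x_0|)\qquad\text{as }x\to x_0.
\end{align*}
\end{assumption}

This condition implies Assumption \ref{a2}.

\begin{theorem}\label{t3}
Under Assumptions \ref{a1} and \ref{a3}, the profile in Theorem \ref{t1} is $\kappa_d$ or
$-\kappa_d$. In particular, Theorem \ref{t2} applies with $\mu_W=2$ and $q_W=r-1$.
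\end{theorem}

By Rademacher's theorem, $T$ is differentiable almost everywhere.
At a non-characteristic point of differentiability, $|\nabla T|<1$. This gives the following.

\begin{corollary}\label{c1}
Under Assumption \ref{a1}, the profile is $\pm\sqrt2$ at every local minimum of $T$.
It is $\pm\kappa_{\nabla T(x_0)}$ at Lebesgue-almost every non-characteristic point $x_0$.
\end{corollary}

Since $W$ determines $d$, Theorem \ref{t3} also shows that $T$ cannot have a conical minimum
such as $T_0+c|x-x_0|$ with $c>0$.
The theorem is deduced from Theorem \ref{t1} and the following Liouville theorem.

\begin{theorem}\label{t4}
Let $W\in C^\infty(\R^3)$ solve (\ref{stat}) on $\R^3$.
If $W$, $\nabla W$ and $y\cdot\nabla W$ are bounded, then $W$ is one of the constants
$0$, $\sqrt2$, $-\sqrt2$.
\end{theorem}

This is a counterpart of the theorem of Giga and Kohn \cite{gk} for the semilinear heat
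equation, and we follow them in looking for a weighted Pohozaev identity.
Equation (\ref{stat}) is elliptic for $|y|<1$ and hyperbolic for $|y|>1$.
Both regions have to be used, because the conclusion is false on $B$ alone.
Radial solutions of (\ref{stat}) were analyzed by ODE methods in \cite{bbmw}.

\section{Example 1: The First Singularity of Wave and Klein--Gordon Fields}\label{s:ex1}

Consider $u_{tt}-\Delta u+m^2u=u^3$, where $m\ge0$, with data in
$H^1(\R^3)\times L^2(\R^3)$. Suppose that the solution is not global.
The data are small far from the origin, and the lifespan tends to infinity as the norm of the
data tends to zero. Hence $T(x)\to\infty$ as $|x|\to\infty$.
So $T$ attains its minimum $T_*$, the first blow-up time.
Corollary \ref{c1} and Theorem \ref{t2}(ii) now give the following statement.

\begin{theorem}\label{t5}
For every $x_0$ with $T(x_0)=T_*$, there are $\iota\in\{-1,1\}$ and $c>0$ such that,
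as $\tau\downarrow0$,
\begin{align*}
 \big\|\tau u(x_0+\tau\,\cdot\,,T_*-\tau)-\iota\sqrt2\big\|_{H^1(B)}
 +\big\|\tau^2u_t(x_0+\tau\,\cdot\,,T_*-\tau)-\iota\sqrt2\big\|_{L^2(B)}=O(\tau^c).
\end{align*}
\end{theorem}

Thus the blow-up behavior conjectured in \cite{bct} for generic data holds, for the cubic
equation at the first blow-up time, for all data.

\section{Example 2: Sign-Changing Profiles}\label{s:ex2}

Write $\Sp^4=\{(y,y')\in\R^3\times\R^2:|y|^2+|y'|^2=1\}$, and let $O(2)$ act on $y'$.
As explained in the Appendix, $\mathcal S$ is the set of $O(2)$-invariant solutions of the
Yamabe equation $-\Delta_{\Sp^4}W+2W=W^3$.
It contains infinitely many sign-changing solutions \cite{ding}, \cite{bbmw}.
The conformal maps which commute with $O(2)$ move them in continuous families.

When $g=0$, every $W\in\mathcal S\setminus\{0\}$ occurs in Theorem \ref{t1}.
Indeed, $W$ is real-analytic on $\Sp^4$ by elliptic regularity.
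Near $y'=0$, it is therefore an analytic function of $y/|y|$ and $|y'|^2=1-|y|^2$.
Hence it extends to a solution of (\ref{stat}) on a ball $|y|<1+\eta$.
Take data which agree for $|x|\le1+\eta/2$ with those of $(1-t)^{-1}W(x/(1-t))$.
By finite speed of propagation, $T(x)\ge1-|x|/(1+\eta)$ near the origin.
Moreover $T(0)=1$, because the $L^6$ norm on $|x|<1-t$ is unbounded as $t\uparrow1$.
So the origin is non-characteristic and its profile is $W$.
In particular, Assumption \ref{a3} cannot be replaced by Assumption \ref{a2} in
Theorem \ref{t3}.

\section{Example 3: Two Space Dimensions}\label{s:ex3}

A solution of (\ref{nlw}) on $\R^2$ is a solution on $\R^3$ which does not depend on $x_3$.
Since no decay of the data is required, Theorems \ref{t1}, \ref{t2}, \ref{t3} and
Corollary \ref{c1} apply to it.
The convergence then takes place in $H^1\times L^2$ of the unit disc with the weight
$(1-|y|^2)^{1/2}$.

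\section{Outline of the Proof of Theorems \ref{t1} and \ref{t2}}\label{s:outline}

\begin{step}
The rescaled solution is bounded (Lemma \ref{l:bound}).
We use the energy of Antonini and Merle \cite{am} and the idea, due to Merle and Zaag
\cite{mz05a}, of averaging its flux over the vertex of the cone.
A proof is included because we need all $r>1$ and uniformity in the vertex.
\end{step}

\begin{step}
The trajectory is precompact, and its limiting trajectories are smooth
(Lemma \ref{l:compact}). Strichartz estimates supply the gain of regularity, as in \cite{dlz}.
\end{step}

\begin{step}
A bounded solution of the linearized equation which exists for all $s\in\R$ and vanishes on
$\partial B$ is zero (Lemma \ref{l:uc}).
The proof is a Carleman estimate on hyperbolic space, in the spirit of \cite{mazzeo}.
\end{step}

\begin{step}
The displacement of the solution over a window is controlled by a weighted average of the flux
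and the perturbation (Lemma \ref{l:obs}).
This follows from Steps 2 and 3 by the compactness--uniqueness method of control theory
\cite{blr}. The same average controls $I'(w)$ and the kinetic energy (Lemma \ref{l:window}).
\end{step}

\begin{step}
Inequality (\ref{loj}) now yields a differential inequality for the tail $R$ of this average.
Following \cite{tadic}, we show that a negative power of $R$ grows linearly
(Lemma \ref{l:rate}). The displacements are then summable.
For damped waves and for asymptotically autonomous equations, the {\L}ojasiewicz--Simon
method goes back to \cite{hj}, \cite{ht}, \cite{cj}.
\end{step}

\section{Proof of Theorems \ref{t1} and \ref{t2}}\label{s:proof}

Assumptions \ref{a1} and \ref{a2} are in force throughout this section.
We write $\cH_k=H^{k+1}(B)\times H^k(B)$ for $k\ge0$, and $\|\cdot\|$ is the norm of $\cH_0$.
For a vertex $P=(a,b)$, let $w_P$ be defined by (\ref{sim}) with $(a,b)$ in place of
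$P_0=(x_0,T_0)$, and let
\begin{align*}
 \bw_P=\big((b-t)u,\ (b-t)^2u_t\big)=\big(w_P,\ \partial_sw_P+y\cdot\nabla w_P+w_P\big).
\end{align*}
The subscript is omitted when $P=P_0$.

Let $S(s)$ be the semigroup which the free wave equation induces on such pairs. It satisfies
\begin{align}\label{semi}
 \|S(s)\|_{\cH_k\to\cH_k}\le C_ke^{-s/2},\qquad s\ge0,\ k\ge0.
\end{align}
To see this for integer $k$, extend the data to $\R^3$, solve the free equation for one unit of
time, and rescale by $\tau=e^{-s}$. The Sobolev norms of the free solution $U$ stay bounded.
The rescaling multiplies $\|U\|_{L^6}$ by $\tau^{1/2}$, and the $L^2$ norms of the derivatives
of order $j\ge1$ by $\tau^{j-1/2}$. Other values of $k$ follow by interpolation.

Each $\bw_P$ is continuous with values in $\cH_0$ and solves
\begin{align}\label{duh}
 \bw(s)=S(s-\sigma)\bw(\sigma)+\int_\sigma^sS(s-\sigma')\big(0,F(\sigma')\big)\,d\sigma',
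 \qquad F=w^3+\xi.
\end{align}
The Strichartz estimate \cite{gv} bounds free waves on $\R^3$ in $L^3_tL^{18}_x$ by the
$\dot H^1\times L^2$ norm of their data. Hence
\begin{align}\label{str}
 \|w\|_{L^3(s,s+1;L^{18}(B))}\le C\|\bw(s)\|+C\|F\|_{L^1(s,s+1;L^2(B))}.
\end{align}
Let $G(u)=\int_0^ug$. Treating the cases $|w|\ge e^{-s/2}$ and $|w|<e^{-s/2}$ separately, and
then integrating in $w$, we get
\begin{align}\label{noise}
 |e^{-3s}g(e^sw)|\le Cs^{-r}(1+|w|^3),\qquad |e^{-4s}G(e^sw)|\le Cs^{-r}(1+w^4)
\end{align}
for $s\ge1$ and $w\in\R$.

The energy and the flux are
\begin{align*}
 E(s)=\frac12\int_Bw_s^2\,dy+I(w(s)),\qquad D(s)=\int_{\partial B}w_s^2.
\end{align*}
The field $\nabla w-(y\cdot\nabla w)y$ is tangent to $\partial B$.
So multiplying (\ref{weq}) by $w_s$ gives
\begin{align}\label{energy}
 E'(s)=-D(s)+\int_B\xi w_s\,dy.
\end{align}
Similarly, for $\phi\in C(H^1(B))\cap C^1(L^2(B))$ with compact support in $s$,
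\begin{align}\label{weak}
 \iint_Bw_s(\phi_s+2y\cdot\nabla\phi+3\phi)
 =2\iint_{\partial B}w_s\phi+\int I'(w)\phi\,ds-\iint_B\xi\phi.
\end{align}
To justify these identities, regard $F$ in (\ref{duh}) as given, and approximate it and the
data by smooth functions.
The energy identity for differences of approximations shows that their boundary values of
$w_s$ converge in $L^2_{loc}$.
Thus the trace of $w$ belongs to $H^1_{loc}$ in $s$, with values in $L^2(\partial B)$, and both
identities pass to the limit.

Fix $0<\delta_0<\delta<1$ such that
\begin{align}\label{slope}
 T(x)\ge T_0-\delta_0|x-x_0|
\end{align}
near $x_0$. Given $t_1\in(0,T_0)$ and $P=(a,b)$ with $b>t_1$, put
\begin{align*}
 \Gamma(P)=\{(x,t):t_1\le t\le b-\delta|x-a|\},\qquad s_P=-\log(b-t_1).
\end{align*}

\begin{lemma}\label{l:bound}
There are $t_1\in(0,T_0)$, a neighborhood $\mathcal U$ of $P_0$ and $K<\infty$ such that the
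following holds for $P\in\mathcal U$.
Inequality (\ref{slope}) is valid on the base of $\Gamma(P)$, and $s_P\ge2$.
If $\Gamma(P)\subset\Omega$ or $P=P_0$, then $\|\bw_P(s)\|\le K$ for all $s\ge s_P$.
\end{lemma}

\begin{proof}
If $t_1$ is close to $T_0$, the base of $\Gamma(P_0)$ lies in the interior of a closed ball
$B_1$ on which (\ref{slope}) holds and $T>t_1$.
Choose $\mathcal U$ so that, for $P\in\mathcal U$, the base of $\Gamma(P)$ lies in $B_1$ and
$0<b-t_1\le2(T_0-t_1)$. We may assume that $s_*=-\log(2(T_0-t_1))\ge2$.
In this proof, $C$ depends only on $\delta$ and $g$.
The constant $C_1$ may also depend on $t_1$ and on $(u,u_t)(t_1)$ in $B_1$, but not on $P$.

Fix $P\in\mathcal U$ with $\Gamma(P)\subset\Omega$.
For $Q=(a,b)\in\Gamma(P)$ with $b>t_1$, define
\begin{align*}
 \Phi(Q)=\int_{s_Q}^\infty\!\!\int_{\partial B}(\partial_sw_Q)^2
 =\int_0^{b-t_1}\!\!\int_{\Sp^2}
 \big|\rho^2(u_t-\omega\cdot\nabla u)-\rho u\big|^2(a+\rho\omega,b-\rho)\,
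 d\omega\,\frac{d\rho}{\rho}.
\end{align*}
Let $\Phi_*$ be the supremum of $\Phi(Q)$ over these $Q$.
Since $\Gamma(P)$ is a compact subset of $\Omega$, scaling gives
$\|\bw_Q(s)\|\le C_Pe^{-s/2}$, where $C_P$ may depend on $P$.
So $\Phi_*<\infty$ by (\ref{noise}) and (\ref{energy}).
Scaling also gives $\|\bw_Q(s_Q)\|\le C_1$. We shall show that $\Phi_*\le C_1$.

Fix $\kappa=(1+1/\delta)/2$. For $Q$ as above and $0<\tau\le b-t_1$, let
\begin{align*}
 Z=\{(x,t):\tau/8\le b-t\le\tau,\ |x-a|\le\kappa(b-t)\}.
\end{align*}
Put $c=(1-\delta\kappa)/32$.
If $(x,t)\in Z$, $c\tau\le\rho\le2c\tau$ and $\omega\in\Sp^2$, then the vertex
$(x-\rho\omega,t+\rho)$ belongs to $\Gamma(Q)\cap\{t>b-\tau\}$.
This set is contained in $\Gamma(P)$ and has volume $C\tau^4$.
Integrating $\Phi\le\Phi_*$ over it and using Fubini's theorem, we obtain
\begin{align*}
 \int_Z\int_{c\tau}^{2c\tau}\!\!\int_{\Sp^2}
 \big|\rho^2(u_t-\omega\cdot\nabla u)-\rho u\big|^2(x,t)\,d\omega\,\frac{d\rho}{\rho}\,dx\,dt
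 \le C\tau^4\Phi_*.
\end{align*}
The two inner integrals define a positive definite quadratic form in
$(\tau^2u_t,\tau^2\nabla u,\tau u)$, with coefficients depending only on $c$. Therefore
\begin{align}\label{h1}
 \int_Z\big(u_t^2+|\nabla u|^2+\tau^{-2}u^2\big)\,dx\,dt\le C\Phi_*.
\end{align}

Next, test (\ref{nlw}) with $\chi^2u$.
Here $\chi$ is a cutoff supported in $Z$, with first derivatives $O(1/\tau)$, which equals $1$
where $\tau/4\le b-t\le\tau/2$ and $|x-a|\le b-t$.
Since $u^4+ug(u)\ge u^4/2-C$, inequality (\ref{h1}) gives $\iint\chi^2u^4\le C\Phi_*+C$.
When $\tau=b-t_1$, we can let $\chi=1$ in the light cone all the way down to $t=t_1$.
This adds the boundary term $\int\chi^2uu_t\,dx$ at $t=t_1$, which is bounded by $C_1$.
As $u^4\,dx\,dt=w_Q^4\,dy\,ds$, it follows that
\begin{align}\label{l4}
 \int_s^{s+1}\!\!\int_Bw_Q^4\le C\Phi_*+C_1,\qquad s\ge s_Q.
\end{align}

Let $\tilde E=E-\int_Be^{-4s}G(e^sw)\,dy$, computed for $w=w_Q$. By (\ref{energy}) and
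(\ref{noise}),
\begin{align*}
 \tilde E'+D=\int_B\big(4e^{-4s}G(e^sw)-w\xi\big)\,dy\le Cs^{-r}\int_B(1+w^4)\,dy.
\end{align*}
Moreover, $\tilde E(s_Q)\le C_1$ and $\tilde E(s)\to0$ as $s\to\infty$.
Integrating and using (\ref{l4}), we find that $\Phi(Q)\le C_1+Cs_*^{1-r}\Phi_*$.
Since $r>1$, we can fix $t_1$ so that $Cs_*^{1-r}\le1/2$. Then $\Phi_*\le2C_1$.

Now (\ref{h1}) with $Q=P$ gives $\int_s^{s+1}\|\bw_P\|^2\le C_1$ for $s\ge s_P$.
Hence, for every $s\ge s_P$, there is $\sigma\in[\max\{s_P,s-1\},s]$ with
$\|\bw_P(\sigma)\|\le C_1$. By (\ref{duh}),
\begin{align*}
 \|\bw_P(s')\|\le C_1+C\int_\sigma^{s'}\|\bw_P\|^2\,\|\bw_P\|,\qquad \sigma\le s'\le s.
\end{align*}
Gronwall's inequality, with the integrable coefficient $\|\bw_P\|^2$, yields
$\|\bw_P(s)\|\le K$.
The case $P=P_0$ follows by taking $P=(x_0,b)$ and letting $b\uparrow T_0$ at fixed $t$.
\end{proof}

\begin{lemma}\label{l:compact}
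Let $\bw_j$ solve (\ref{duh}) on $[s_j,\infty)$, where $s_j\ge1$, and let $\|\bw_j\|\le K$.
Suppose that $\sigma_j-s_j\to\infty$.
Then a subsequence of $\bw_j(\sigma_j+\cdot)$ converges in $C_{loc}(\R;\cH_0)$ to a solution
$\bw_\infty$ of (\ref{duh}) with $\xi=0$.
The function $w_\infty$ is smooth on $\overline B\times\R$, and each of its derivatives is
bounded in terms of $K$ and the order only.
\end{lemma}

\begin{proof}
By the Sobolev and H\"older inequalities,
\begin{align*}
 \|w^3\|_{H^{2/3}(B)}\le C\|w^3\|_{W^{1,18/11}(B)}\le C\|w\|_{L^{18}(B)}^2\|w\|_{H^1(B)}.
\end{align*}
So (\ref{str}) bounds $\int_s^{s+1}\|w_j^3\|_{H^{2/3}}$ in terms of $K$.
Apply (\ref{duh}) on $[s_j,\sigma_j+s]$ for a fixed $s$.
By (\ref{semi}), the contribution of $w_j^3$ is bounded in $\cH_{2/3}$.
The contributions of the data and of $\xi$ tend to zero in $\cH_0$.
Hence the sequence $\bw_j(\sigma_j+s)$ is precompact in $\cH_0$.
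Pass to a subsequence which converges at every negative integer $s$.
The map $w\mapsto w^3$ is Lipschitz from bounded subsets of $H^1$ to $L^2$, so Gronwall's
inequality gives locally uniform convergence.

The limit is bounded, and so it satisfies
$\bw_\infty(s)=\int_{-\infty}^sS(s-\sigma)(0,w_\infty^3(\sigma))\,d\sigma$.
The estimate above bounds it in $\cH_{2/3}$.
Since $H^{5/3}\subset L^\infty$, the function $w_\infty^3$ is then bounded in $H^1$, and
$\bw_\infty$ is bounded in $\cH_1$.
As $H^k(B)$ is an algebra for $k\ge2$, induction gives bounds in every $\cH_k$.
The derivatives in $s$ are bounded by means of the equation.
\end{proof}

\begin{lemma}\label{l:uc}
Let $V$ be smooth on $\overline B\times\R$ and bounded together with each of its derivatives.
Let $\bv:\R\to\cH_0$ be bounded, with first component $v$, and suppose that
\begin{align}\label{lin}
 \bv(s)=\int_{-\infty}^sS(s-\sigma)\big(0,V(\sigma)v(\sigma)\big)\,d\sigma,\qquad s\in\R.
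\end{align}
If $v=0$ on $\partial B\times\R$, then $\bv=0$.
\end{lemma}

\begin{proof}
By (\ref{semi}) and (\ref{lin}), a bound for $\bv$ in $\cH_k$ implies one in $\cH_{k+1}$.
So $v$ is smooth and all its derivatives are bounded.
Introduce coordinates $(\tau,\rho,\omega)\in\R\times(0,\infty)\times\Sp^2$ and a function
$\psi$ by
\begin{align*}
 y=\omega\tanh\rho,\qquad s=\tau-\log\cosh\rho,\qquad \psi=|y|\,v.
\end{align*}
If the vertex is placed at the origin, then $t=-e^{-\tau}\cosh\rho$ and
$|x|=e^{-\tau}\sinh\rho$. Moreover $\psi=|x|U$, where $U=e^sv$ solves
$U_{tt}-\Delta U=t^{-2}VU$. Consequently,
\begin{align}\label{hyp}
 \mathcal P\psi:=\psi_{\tau\tau}-\psi_{\rho\rho}-\frac{\Delta_\omega\psi}{\sinh^2\rho}
 =\frac{V\psi}{\cosh^2\rho}.
\end{align}

We first show that, for every $k\ge1$, the function $\psi$ and all its derivatives are
$O(e^{-2k\rho})$ as $\rho\to\infty$, uniformly in $\tau$ and $\omega$.
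For $k=1$, this follows from $v|_{\partial B}=0$, since $1-\tanh\rho$ and its derivatives are
$O(e^{-2\rho})$.
Suppose that it holds for $k$, and let $\tilde\psi$ be $\psi$ or one of its derivatives.
By (\ref{hyp}),
\begin{align*}
 (\partial_\rho\mp\partial_\tau)(\partial_\rho\pm\partial_\tau)\tilde\psi=O(e^{-2(k+1)\rho}).
\end{align*}
Integration along characteristics from $\rho=\infty$ gives the same bound for
$(\partial_\rho\pm\partial_\tau)\tilde\psi$, and hence for $\tilde\psi_\rho$.
One more integration gives it for $\tilde\psi$.

Let $h(\rho)=\log\cosh\rho$. Then
\begin{align*}
 h''=1-h'^2=\cosh^{-2}\rho,\qquad (h'h'')'=-\tfrac12h''''=h''(1-3h'^2).
\end{align*}
Take $\chi\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$.
For $L\ge1$ and $\lambda\ge4$, put $\Psi=\chi(\tau/L)\psi$ and $\phi=e^{\lambda h}\Psi$.
Then $e^{\lambda h}\mathcal P\Psi=\mathcal P_1\phi+\mathcal P_2\phi$, where
\begin{align*}
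 \mathcal P_1=\mathcal P-\lambda^2h'^2,\qquad
 \mathcal P_2=2\lambda h'\partial_\rho+\lambda h''.
\end{align*}
We integrate by parts with respect to $d\tau\,d\rho\,d\omega$.
There are no boundary terms at infinity, by the decay just proved.
There are none at $\rho=0$, where $h'=O(\rho)$, $\phi=O(\rho)$ and
$\nabla_\omega\phi=O(\rho^2)$. We get
\begin{align*}
 2\int\mathcal P_1\phi\,\mathcal P_2\phi
 &=\int\Big(4\lambda h''\phi_\rho^2+(4\lambda^3h'^2h''-\lambda h'''')\phi^2
 +\frac{4\lambda|\nabla_\omega\phi|^2}{\sinh^2\rho}\Big),\\
 0\le2\lambda\int h''(\phi_\rho+\lambda h'\phi)^2
 &=\int\Big(2\lambda h''\phi_\rho^2+\big(2\lambda^3h'^2h''-2\lambda^2(h'h'')'\big)\phi^2\Big).
\end{align*}
Subtract the second line from the first. Since $\lambda^3\ge3(\lambda^2+\lambda)$, this gives
\begin{align}\label{carl}
 \int e^{2\lambda h}(\mathcal P\Psi)^2
 \ge\int h''\phi^2\big(2\lambda^3h'^2+2(\lambda^2+\lambda)(1-3h'^2)\big)
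 \ge2\lambda^2\int h''e^{2\lambda h}\Psi^2.
\end{align}
By (\ref{hyp}),
$\mathcal P\Psi=h''V\Psi+2L^{-1}\chi'(\tau/L)\psi_\tau+L^{-2}\chi''(\tau/L)\psi$.
Fix $\lambda$ with $\lambda^2\ge2\sup V^2$.
Then the first term can be absorbed in the right-hand side of (\ref{carl}).
The other two terms carry a factor $L^{-1}$ and are supported where $|\tau|\le CL$. Hence
\begin{align*}
 \lambda^2\int_{|\tau|\le L}h''e^{2\lambda h}\psi^2\le\frac{C_\lambda}{L}.
\end{align*}
Letting $L\to\infty$, we obtain $\psi=0$. So $v=0$, and $\bv=0$ by (\ref{lin}).
\end{proof}

From now on, $\bw=\bw_{P_0}$ and $s_0=s_{P_0}$.
We put $\zeta(s)=s^{-r}$, except in the proof of Theorem \ref{t2}(ii), where
$\zeta(s)=e^{-\nu s}$.
In both cases, Lemma \ref{l:bound} gives $\|\xi(s)\|_{L^2(B)}\le C\zeta(s)$.
Since $E$ is bounded and $\zeta$ is integrable, (\ref{energy}) shows that
\begin{align}\label{finite}
 \int_{s_0}^\infty D<\infty,\qquad E_\infty=\lim_{s\to\infty}E(s)\ \text{ exists}.
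\end{align}
For $s\ge s_0$ and a parameter $\varepsilon>0$, define
\begin{align*}
 \vartheta(s)=\max_{0\le h\le1}\|\bw(s+h)-\bw(s)\|,\qquad
 N(s)=\int_{s_0}^\infty e^{-\varepsilon|\sigma-s|}\big(D(\sigma)+\zeta^2(\sigma)\big)\,d\sigma.
\end{align*}
The function $N$ is continuous, positive and integrable, and it tends to zero.
We shall often use the inequality $N(s')\le e^{\varepsilon|s'-s|}N(s)$.

\begin{lemma}\label{l:obs}
There are $\varepsilon>0$ and $C<\infty$ such that $\vartheta^2(s)\le CN(s)$ for all
$s\ge s_0$.
\end{lemma}

\begin{proof}
Let $\beta(s)=\big(\int_s^{s+1}D+\zeta^2(s)\big)^{1/2}$.
Since $\beta^2(s)\le C\int_s^{s+1}(D+\zeta^2)$, it is enough to find an integer $j\ge1$ such
that
\begin{align*}
 \vartheta(s)\le j\sup_{\sigma\ge s_0}e^{-|\sigma-s|/j}\beta(\sigma)\qquad\text{for all }s\ge s_0.
\end{align*}
Suppose that, for every $j$, this fails at some point $s_j$.
The function $\vartheta$ is continuous and bounded by $2K$.
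So $e^{-|\sigma-s_j|/j}\vartheta(\sigma)$ attains a positive maximum at some $\sigma_j$.
By the triangle inequality, for all $\sigma\ge s_0$,
\begin{align}\label{sel}
 \vartheta(\sigma)\le e^{|\sigma-\sigma_j|/j}\vartheta(\sigma_j),\qquad
 \beta(\sigma)\le j^{-1}e^{|\sigma-\sigma_j|/j}\vartheta(\sigma_j).
\end{align}
In particular $\zeta(\sigma_j)\le2K/j$, so $\sigma_j\to\infty$.

Choose $h_j\in[0,1]$ which realizes $\vartheta(\sigma_j)$, and set
\begin{align*}
 \bv_j(s)=\frac{\bw(\sigma_j+s+h_j)-\bw(\sigma_j+s)}{\vartheta(\sigma_j)},
 \qquad s\ge s_0-\sigma_j.
\end{align*}
Then $\|\bv_j(0)\|=1$ and $\|\bv_j(s)\|\le e^{|s|/j}$.
The pair $\bv_j$ satisfies Duhamel's formula with forcing $V_jv_j+\eta_j$, where
\begin{align*}
 V_j(s)=w^2(\sigma_j+s+h_j)+w(\sigma_j+s+h_j)\,w(\sigma_j+s)+w^2(\sigma_j+s)
\end{align*}
and $\eta_j$ is the corresponding normalized difference of $\xi$.
By (\ref{sel}) and the Cauchy--Schwarz inequality in $s$,
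\begin{align}\label{small}
 \|\eta_j(s)\|_{L^2(B)}+\|v_j(s)\|_{L^2(\partial B)}\le Cj^{-1}e^{|s|/j}.
\end{align}

We now pass to a subsequence. By Lemma \ref{l:compact}, we may assume that $h_j$ converges and
that $V_j\to V$ in $C_{loc}(\R;L^3(B))$, where $V$ is as in Lemma \ref{l:uc}.
Locally in $s$, the functions $v_j$ are bounded in $H^1(B)$ and $\partial_sv_j$ are bounded in
$L^2(B)$. So we may also assume that $v_j\to v$ in $C_{loc}(\R;L^2(B))$, and weakly in $H^1(B)$
for each $s$.
Then $\|v(s)\|_{H^1}\le1$, and $v(s)$ has zero trace by (\ref{small}). Furthermore,
\begin{align*}
 \|V_jv_j-Vv\|_{L^2}\le\|V_j-V\|_{L^3}\|v_j\|_{L^6}+\|V\|_{L^\infty}\|v_j-v\|_{L^2}\to0
\end{align*}
locally uniformly in $s$.
Write Duhamel's formula for $\bv_j$ on $[s-L,s]$, let $j\to\infty$, and then let $L\to\infty$.
By (\ref{semi}), $\bv_j(s)$ converges strongly in $\cH_0$ to the right-hand side of
(\ref{lin}).
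The limit $\bv$ is bounded, has first component $v$, and satisfies $\|\bv(0)\|=1$.
This contradicts Lemma \ref{l:uc}.
\end{proof}

We keep this value of $\varepsilon$ for the rest of the section.

\begin{lemma}\label{l:window}
For $s\ge s_0+2$,
\begin{align*}
 \|I'(w(s))\|_{X'}^2+\int_s^{s+1}\|w_s\|_{L^2(B)}^2\le CN(s).
\end{align*}
\end{lemma}

\begin{proof}
Put $n=N(s)^{1/2}$ and $v(\sigma)=w(\sigma)-w(s)$.
For $|\sigma-s|\le2$, Lemma \ref{l:obs} and the definition of $N$ give
\begin{align}\label{local}
 \|v(\sigma)\|_{H^1}+\|\xi(\sigma)\|_{L^2}+\|I'(w(\sigma))-I'(w(s))\|_{X'}\le Cn,
 \qquad \int_{s-2}^{s+2}D\le Cn^2.
\end{align}
Let $\chi\ge0$ be a translate of a fixed smooth cutoff, supported in $(s-2,s+2)$ and equal to
$1$ on $[s,s+1]$.
Apply (\ref{weak}) to $\chi(\sigma)\phi(y)$, where $\phi\in H^1(B)$.
The derivatives of $w$ and $v$ in time coincide, so integration by parts in $\sigma$ and in $y$
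gives
\begin{align*}
 \int\chi\,I'(w)\phi\,d\sigma=\iint_B\big(-\chi''v+\chi'(2y\cdot\nabla v+3v)+\chi\xi\big)\phi.
\end{align*}
The right-hand side is at most $Cn\|\phi\|_{L^2}$ in absolute value.
By (\ref{local}) and the density of $H^1(B)$ in $X$, it follows that
$\|I'(w(\sigma))\|_{X'}\le Cn$ for $|\sigma-s|\le2$.

Next apply (\ref{weak}) to $\chi^2v$. With $A^2=\iint_B\chi^2w_s^2$, we obtain
\begin{align*}
 A^2={}&-\iint_B\chi w_s\big(2\chi'v+2\chi\,y\cdot\nabla v+3\chi v\big)
 +2\iint_{\partial B}\chi^2w_sv\\
 &+\int\chi^2I'(w)v\,d\sigma-\iint_B\chi^2\xi v
 \ \le\ CnA+Cn^2.
\end{align*}
Hence $A\le Cn$.
\end{proof}

\begin{lemma}\label{l:rate}
Suppose that, for some $\mu\in(1,2]$ and all large $s$,
\begin{align}\label{lojtraj}
 |I(w(s))-E_\infty|\le C\|I'(w(s))\|_{X'}^{\mu}.
\end{align}
Let $q=\min\{r,1/(2-\mu)\}-1$, where $1/0=\infty$. If $\zeta(s)=s^{-r}$, then
\begin{align*}
 \sup_{s'\ge s}\|\bw(s')-\bw(s)\|=O(s^{-q}).
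\end{align*}
If $\zeta(s)=e^{-\nu s}$ and $\mu=2$, the same supremum is $O(e^{-cs})$ for some $c>0$.
\end{lemma}

\begin{proof}
Let $R(s)=\int_s^\infty N$ and $\Xi(s)=\int_s^\infty\zeta^2$.
Throughout, $s$ is so large that $N(s)\le1$ and $R(s)\le1$. By Fubini's theorem,
\begin{align}\label{fub}
 R(s)\le\frac2\varepsilon\int_s^\infty(D+\zeta^2)+\frac1\varepsilon N(s).
\end{align}
Lemma \ref{l:window} provides $s'\in[s,s+1]$ with $\|w_s(s')\|_{L^2}^2\le CN(s)$.
Together with (\ref{lojtraj}), it gives $E(s')-E_\infty\le CN(s)^{\mu/2}$.
Summing the same lemma over windows, we get $\int_s^\infty\|w_s\|_{L^2}^2\le CR(s)$.
Hence, by (\ref{energy}),
\begin{align*}
 \int_s^\infty D=\int_s^{s'}D+E(s')-E_\infty+\int_{s'}^\infty\!\!\int_B\xi w_s
 \le CN(s)^{\mu/2}+C\big(\Xi(s)R(s)\big)^{1/2}.
\end{align*}
Insert this in (\ref{fub}) and apply Young's inequality. Since $N=-R'$, we arrive at
\begin{align}\label{ode}
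 R\le C_2(-R')^{\mu/2}+C_2\,\Xi
\end{align}
on some half-line $[s_1,\infty)$.

Let $\zeta(s)=s^{-r}$, and put $p=2q+1$.
Then $p\le2r-1$ and $2/\mu\le1+1/p$. In particular, $\Xi(s)\le s^{-p}$.
Consider the singular Lyapunov function $Y=R^{-1/p}$.
If $Y(s)\le(2C_2)^{-1/p}s$, then $R(s)\ge2C_2\Xi(s)$, and (\ref{ode}) gives
\begin{align*}
 -R'(s)\ge c_1R(s)^{2/\mu}\ge c_1R(s)^{1+1/p},\qquad c_1=(2C_2)^{-2/\mu}.
\end{align*}
In other words, $Y'(s)\ge c_1/p$ at such a point.
Choose $0<c_2<\min\{(2C_2)^{-1/p},\,c_1/p,\,Y(s_1)/s_1\}$.
The function $Y(s)-c_2s$ is positive at $s_1$ and has a positive derivative at each of its
zeros. So it has no zeros, and $R(s)\le(c_2s)^{-p}$. Consequently,
\begin{align*}
 \int_s^{2s}N^{1/2}\le\big(sR(s)\big)^{1/2}\le Cs^{-q}.
\end{align*}
Summing over dyadic intervals and using Lemma \ref{l:obs}, we conclude that
\begin{align*}
 \sup_{s'\ge s}\|\bw(s')-\bw(s)\|\le\sum_{k=0}^\infty\vartheta(s+k)
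 \le C\int_s^\infty N^{1/2}\le Cs^{-q}.
\end{align*}

If $\zeta(s)=e^{-\nu s}$ and $\mu=2$, then (\ref{ode}) is linear and shows that $R$ decays
exponentially. So does $\vartheta$, because $\vartheta^2\le CN\le CR$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t1} and \ref{t2}]
By Lemmas \ref{l:bound} and \ref{l:compact}, the trajectory of $w$ is precompact in $H^1(B)$.
Its limit set $\Lambda$ is compact and consists of smooth functions.
Since $N(s)\to0$, Lemma \ref{l:window} gives $\Lambda\subset\mathcal S$.
It also gives points $s'\in[s,s+1]$ at which $\|w_s(s')\|_{L^2}\to0$.
As $\vartheta(s)\to0$, it follows from (\ref{finite}) that $I(w(s))\to E_\infty$.
So $I=E_\infty$ on $\Lambda$.

Cover $\Lambda$ by finitely many of the neighborhoods in Remark \ref{r:loj}.
Since $\|I'(w(s))\|_{X'}\to0$, inequality (\ref{lojtraj}) holds with the smallest of the
corresponding exponents.
By Lemma \ref{l:rate}, $\bw(s)$ converges in $\cH_0$.
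Thus $w(s)$ converges in $H^1(B)$ to some $W\in\mathcal S$, and $w_s(s)$ converges in $L^2(B)$.
The latter limit is zero, as one sees along the points $s'$.
Now (\ref{lojtraj}) holds with $\mu=\mu_W$.
A second application of Lemma \ref{l:rate} gives both parts of Theorem \ref{t2}.

It remains to exclude $W=0$. By (\ref{semi}), (\ref{duh}) and (\ref{noise}), every solution
of (\ref{duh}) satisfies
\begin{align*}
 \|\bw(s)\|\le C\|\bw(\sigma)\|+C\sigma^{-r}+C\sup_{[\sigma,s]}\|\bw\|^3,\qquad 1\le\sigma\le s.
\end{align*}
Hence there are $\eta>0$ and $\sigma_*$ such that data of norm less than $\eta$, given at a time
$\sigma>\sigma_*$, produce a solution for all $s\ge\sigma$.
If $W=0$, choose $\sigma>\sigma_*$ with $\|\bw(\sigma)\|<\eta$, and let $t=T_0-e^{-\sigma}$.
At this time $t$, both strict inequalities remain true for the vertex $(x_0,b)$ if $b>T_0$ is
close to $T_0$.
Then $u$ exists in the open backward light cone of $(x_0,b)$.
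This contradicts the definition of $T(x_0)$.
\end{proof}

\section{Proof of Theorems \ref{t3} and \ref{t4}}\label{s:proof2}

\begin{proof}[Proof of Theorem \ref{t4}]
Write $y=\rho\omega$ and $k(\rho)=\rho^2(1-\rho^2)$. Equation (\ref{stat}) becomes
\begin{align}\label{polar}
 (kW_\rho)_\rho+\Delta_\omega W+\rho^2(W^3-2W)=0.
\end{align}
For $\rho>0$, $\rho\ne1$, define
\begin{align*}
 \ell=\frac12\log\Big|\frac{1+\rho}{1-\rho}\Big|,\qquad
 \phi=\frac{3\rho^2-1}{2\rho}\,\ell-\frac32,\qquad
 A=\frac{\rho-3\rho^3-(1-\rho^2)(1+3\rho^2)\,\ell}{2},
\end{align*}
and let $\alpha=A/\rho^2$.
(The function $\rho\phi$ is the Legendre function $Q_2$, and $\phi$ solves the linearization of
(\ref{polar}) at $\sqrt2$.)
Since $\ell'=1/(1-\rho^2)$, differentiation gives
\begin{align}\label{rel}
 A'=4\rho^2\phi,\qquad k\phi'=-A.
\end{align}

Multiply (\ref{polar}) by $M=\alpha W_\rho+\phi W$. By (\ref{rel}), the three terms give
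\begin{align*}
 (kW_\rho)_\rho M
 &=\Big(\frac{k\alpha}{2}W_\rho^2+k\phi WW_\rho+\frac A2W^2\Big)_\rho
 +c_1W_\rho^2-2\rho^2\phi W^2,\\
 \int_{\Sp^2}M\Delta_\omega W
 &=-\Big(\frac\alpha2\int_{\Sp^2}|\nabla_\omega W|^2\Big)_\rho
 +c_2\int_{\Sp^2}|\nabla_\omega W|^2,\\
 \rho^2(W^3-2W)M
 &=\Big(A\Big(\frac{W^4}{4}-W^2\Big)\Big)_\rho+2\rho^2\phi W^2,
\end{align*}
where
\begin{align*}
 c_1&=\frac{k'\alpha-k\alpha'}{2}-k\phi=\Big(\frac2\rho-3\rho\Big)A-3k\phi
 =1-\frac{(1-\rho^2)\,\ell}{\rho},\\
 c_2&=\frac{\alpha'}{2}-\phi=\phi-\frac{A}{\rho^3}=\frac{(1+\rho^2)\,\ell-\rho}{2\rho^3}.
\end{align*}
The terms $\pm2\rho^2\phi W^2$ cancel. Therefore the function
\begin{align*}
 J(\rho)=\int_{\Sp^2}\bigg[A\Big(\frac{1-\rho^2}{2}W_\rho^2
 -\frac{|\nabla_\omega W|^2}{2\rho^2}+\frac{W^4}{4}-\frac{W^2}{2}\Big)
 +k\phi WW_\rho\bigg]d\omega
\end{align*}
satisfies
\begin{align}\label{mono}
 J'(\rho)=-\int_{\Sp^2}\big(c_1W_\rho^2+c_2|\nabla_\omega W|^2\big)\,d\omega,\qquad\rho\ne1.
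\end{align}
For $\rho<1$ we have $\rho<\ell<\rho/(1-\rho^2)$, and for $\rho>1$ we have $\ell>1/\rho$.
So $c_1>0$ and $c_2>0$ on both sides of $\rho=1$.

Since $(1-\rho^2)\ell\to0$ as $\rho\to1$, the functions $A$ and $k\phi$ extend continuously to
$\rho=1$. So does $J$, which is thus non-increasing on $(0,\infty)$.
As $\rho\to0$, we have $A=O(\rho^3)$ and $k\phi=O(\rho^2)$, and hence $J\to0$.
As $\rho\to\infty$, the expansion $\ell=\rho^{-1}+\rho^{-3}/3+O(\rho^{-5})$ gives
$A=O(\rho^{-1})$ and $k\phi=O(1)$.
By hypothesis, $W$, $\rho W_\rho$ and $\rho^{-1}\nabla_\omega W$ are bounded, so
$J=O(\rho^{-1})$.
It follows that $J\equiv0$, and (\ref{mono}) shows that $W$ is constant.
Finally, (\ref{polar}) gives $W^3=2W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Take $|d|<\delta_0<\delta<1$ in Lemma \ref{l:bound}. Let
\begin{align*}
 \Sigma=\{(x,t):t<d\cdot x\},\qquad u_\lambda(x,t)=\lambda u(x_0+\lambda x,T_0+\lambda t).
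\end{align*}
We construct a limit of $u_\lambda$ on $\Sigma$, show that it is self-similar, and apply
Theorem \ref{t4}.

\emph{The limit.}
Fix $(a,b)\in\Sigma$, and let $P_\lambda=(x_0+\lambda a,T_0+\lambda b)$.
We claim that $\Gamma(P_\lambda)\subset\Omega$ for small $\lambda>0$. This means that
\begin{align*}
 T(x_0+z)-T_0>\lambda b-\delta|z-\lambda a|
\end{align*}
whenever $x_0+z$ is in the base of $\Gamma(P_\lambda)$.
Fix $L>(|a|+|b|)/(\delta-\delta_0)$.
For $|z|\ge L\lambda$, the inequality follows from (\ref{slope}).
For $|z|\le L\lambda$, Assumption \ref{a3} gives
\begin{align*}
 T(x_0+z)-T_0\ge d\cdot z-o(\lambda)\ge\lambda\,d\cdot a-\delta|z-\lambda a|-o(\lambda),
\end{align*}
and $d\cdot a>b$. This proves the claim.

In similarity variables with vertex $(a,b)$, the function $u_\lambda$ becomes
$w_{P_\lambda}(y,s-\log\lambda)$. So Lemmas \ref{l:bound} and \ref{l:compact} apply to it, with
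a constant $K$ independent of $(a,b)$.
Use a diagonal argument over a countable dense set of vertices in $\Sigma$.
Their open backward light cones cover $\Sigma$.
We obtain a sequence $\lambda_j\to0$ along which $u_\lambda$ converges in $L^2_{loc}(\Sigma)$
to a smooth solution $U$ of $U_{tt}-\Delta U=U^3$.
In the cone of such a vertex $(a,b)$, the derivatives of order $n$ of $U$ are bounded by
$C_n(b-t)^{-1-n}$. Letting $(a,b)\to(x,d\cdot x)$, we get
\begin{align}\label{half}
 |\partial^nU(x,t)|\le C_n(d\cdot x-t)^{-1-n}\qquad\text{on }\Sigma,\quad n\ge0.
\end{align}
By Theorem \ref{t1},
\begin{align}\label{inside}
 U(x,t)=|t|^{-1}W(x/|t|)\qquad\text{for }|x|<-t.
\end{align}

\emph{Self-similarity outside the light cone.}
For $\theta>0$, the function $U_\theta(x,t)=\theta U(\theta x,\theta t)$ solves the same
equation and also satisfies (\ref{half}) and (\ref{inside}).
Fix $(a,b)\in\Sigma$, and let $v$ be $U-U_\theta$ written in similarity variables with this
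vertex. In its backward light cone, $d\cdot x-t\ge(1-|d|)(b-t)$.
So (\ref{half}) shows that all derivatives of $v$ are bounded on $\overline B\times\R$.
By (\ref{inside}), $v$ vanishes for $|y|<1-(|a|+|b|)e^s$.
Taylor's formula then gives $\|\bv(\sigma)\|=O(e^{n\sigma})$ as $\sigma\to-\infty$, for
every $n$.
On the other hand, $v$ solves a linear equation with a bounded potential.
By Duhamel's formula and Gronwall's inequality,
\begin{align*}
 \|\bv(s)\|\le Ce^{C(s-\sigma)}\|\bv(\sigma)\|,\qquad\sigma\le s.
\end{align*}
Taking $n>C$ and letting $\sigma\to-\infty$, we find that $v=0$.
Hence $U=U_\theta$ on $\Sigma$ for all $\theta>0$.

\emph{Conclusion.}
Pass to Lorentz coordinates $(x',t')$ with $t'=(t-d\cdot x)/\sqrt{1-|d|^2}$.
This linear change of variables preserves the equation, commutes with dilations, and maps
$\Sigma$ onto $\{t'<0\}$.
Therefore $U=|t'|^{-1}\tilde W(x'/|t'|)$, where $\tilde W$ is a smooth solution of (\ref{stat})
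on $\R^3$.
At $t'=-1$, the bounds (\ref{half}) show that $\tilde W$, $\nabla\tilde W$ and
$\partial_{t'}U=\tilde W+y\cdot\nabla\tilde W$ are bounded.
By Theorem \ref{t4}, $\tilde W$ is $0$ or $\pm\sqrt2$. It is not zero, because $W\ne0$. Thus
\begin{align*}
 U(x,t)=\pm\frac{\sqrt{2(1-|d|^2)}}{d\cdot x-t},
\end{align*}
and (\ref{inside}) gives $W=\pm\kappa_d$.
\end{proof}

\section*{Appendix}

We verify Remark \ref{r:loj} by Simon's reduction \cite{simon}.

Regard a function $\phi(y)$ on $B$ as an $O(2)$-invariant function on $\Sp^4$, in the notation
of Section \ref{s:ex2}.
The projection $(y,y')\mapsto y$ carries the surface measure to $2\pi\,dy$, and
$|\nabla_{\Sp^4}\phi|^2=|\nabla\phi|^2-(y\cdot\nabla\phi)^2$.
Invariant polynomials on $\Sp^4$ are polynomials in $y$, and they are dense among the invariant
functions in $H^1(\Sp^4)$.
Hence $X$ is the invariant subspace of $H^1(\Sp^4)$, and
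\begin{align*}
 I(\phi)=\frac1{2\pi}\int_{\Sp^4}\Big(\frac12|\nabla_{\Sp^4}\phi|^2+\phi^2-\frac14\phi^4\Big).
\end{align*}
Since $H^1(\Sp^4)\subset L^4(\Sp^4)$, this is a continuous polynomial on $X$.

Let $\nabla I$ denote its gradient in the Hilbert space $X$, and let $W\in\mathcal S$.
As $W$ is bounded, the Hessian of $I$ at $W$ is the identity minus a compact self-adjoint
operator. So its kernel $\mathcal K$ is finite-dimensional, and it is invertible on
$\mathcal K^\perp$. Let $\Pi$ be the orthogonal projection onto $\mathcal K$.
By the analytic implicit function theorem, for small $k\in\mathcal K$ there is a unique small
$\theta(k)\in\mathcal K^\perp$ such that
\begin{align*}
 (1-\Pi)\nabla I\big(W+k+\theta(k)\big)=0.
\end{align*}
The function $f(k)=I(W+k+\theta(k))$ is analytic, and $\nabla f(k)=\nabla I(W+k+\theta(k))$.

For $\phi$ near $W$, put $k=\Pi(\phi-W)$ and $\bar\phi=W+k+\theta(k)$.
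Invertibility on $\mathcal K^\perp$ gives $\|\phi-\bar\phi\|_X\le C\|\nabla I(\phi)\|_X$.
Since $\nabla I(\bar\phi)$ is orthogonal to $\phi-\bar\phi$, Taylor's formula yields
\begin{align}\label{red}
 \|\nabla f(k)\|_X\le C\|\nabla I(\phi)\|_X,\qquad |I(\phi)-f(k)|\le C\|\nabla I(\phi)\|_X^2.
\end{align}
By {\L}ojasiewicz's theorem \cite{loj}, an analytic function $f$ on a finite-dimensional space
satisfies $|f(k)-f(0)|\le C\|\nabla f(k)\|^\mu$ near $0$ for some $\mu\in(1,2]$.
Together with (\ref{red}), this proves (\ref{loj}).

For $W=\kappa_0=\sqrt2$, the kernel consists of the invariant solutions of
$-\Delta_{\Sp^4}\phi=4\phi$. So it is spanned by $y_1,y_2,y_3$.
The functions $\kappa_d$ are critical points, and
$\partial_{d_i}\kappa_d|_{d=0}=-\sqrt2\,y_i$.
Hence the vectors $\Pi(\kappa_d-\kappa_0)$ fill a neighborhood of $0$ in $\mathcal K$, on which
$\nabla f=0$. So $f$ is constant near $0$, and (\ref{red}) gives $\mu_W=2$.

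Finally, $\kappa_d/\sqrt2$ is the conformal factor of a M\"obius transformation $\Theta$ of
$\Sp^4$ which commutes with $O(2)$.
By conformal invariance of the Yamabe functional, the map
$\phi\mapsto\pm(\kappa_d/\sqrt2)\,\phi\circ\Theta$ is a linear isometry of $X$ which preserves
$I$. It sends $\kappa_0$ to $\pm\kappa_d$, so $\mu_W=2$ for these profiles as well.

\end{document}
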